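\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\dimP}{\dim_{\mathrm P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\numberwithin{equation}{section}
\title{Sticky Furstenberg Sets in Three and Four Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A subset of $\R^n$ that meets a line of every direction in dimension at least $s$ is conjectured to have Hausdorff dimension at least
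\[
\frac{n-1}{2}+\frac{n+1}{2}\,s .
\]
We prove this in $\R^3$ and $\R^4$, for every $0<s\le1$, when the lines form a sticky family, that is, a family of packing dimension $n-1$. Sticky examples show that the bound cannot be improved. The proof rests on a sum-product theorem in $\R^m$ that collects the planar gain once in each coordinate. Its hypotheses are verified by showing that an obstructing line or hyperplane cannot move with the height, even in a fractal way. The only deep input is the planar theorem of Ren and Wang.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main results}
We write $\dimH$ and $\dimP$ for Hausdorff and packing dimension. A family $\LL$ of lines in $\R^n$ is \emph{sticky} if its set of directions has Hausdorff dimension $n-1$ and $\dimP\LL=n-1$.

\begin{theorem}\label{thm:main}
Let $n\in\{3,4\}$ and $0<s\le1$. Suppose that $\LL$ is a sticky family of lines in $\R^n$, and that $E\subset\R^n$ satisfies $\dimH(E\cap\ell)\ge s$ for every $\ell\in\LL$. Then
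\begin{equation}\label{eq:main}
\dimH E\ge\frac{n-1}{2}+\frac{n+1}{2}\,s .
\end{equation}
\end{theorem}

The bound is $1+2s$ in $\R^3$ and $(3+5s)/2$ in $\R^4$. No regularity is required of the sets $E\cap\ell$. Stickiness does not change the expected answer:

\begin{theorem}\label{thm:sharp}
For all $n\ge2$ and $0<s\le1$ there are a compact set $E\subset\R^n$ and a sticky family $\LL$, with a line in every direction, such that $\dimH(E\cap\ell)\ge s$ for all $\ell\in\LL$ and
$\dimH E\le\frac{n-1}{2}+\frac{n+1}{2}s$.
\end{theorem}

We do not prove the full conjecture. Stickiness is used in an essential way, and the argument stops at $n=4$. The restriction on $n$ enters only in the short Section~\ref{sec:bound}. The main tools, Theorem~\ref{thm:ABC} and Propositions~\ref{prop:line} and~\ref{prop:hyp}, hold in every dimension.

\subsection{Background}
The case $n=2$ of \eqref{eq:main}, without stickiness, is the problem recorded by Wolff~\cite{Wolff}. Orponen and Shmerkin~\cite{OS} solved it for line families of equal Hausdorff and packing dimension, by means of their $ABC$ sum-product theorem. Ren and Wang~\cite{RW} used that case to obtain the general one. The Kakeya problem in $\R^3$ was also solved in this order: Wang and Zahl treated sticky sets in~\cite{WZ1} and all sets in~\cite{WZ2}. Theorem~\ref{thm:main} is the analogue of these first steps for Furstenberg sets in $\R^3$ and $\R^4$. At $s=1$ it gives a short proof of the sticky Kakeya theorem in both dimensions.

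The exponent in \eqref{eq:main} for $n\ge3$ appears in the work of Zhang~\cite{Zhang}, who proved it in a discrete model. Wang and Wu~\cite{WW} connected estimates of this kind with the restriction conjecture.

\subsection{Recent progress in higher dimensions}
For hyperplanes, the sharp Furstenberg bound is due to Cs\"ornyei and Stull~\cite{CS} when $s>n-2$, and to Nie~\cite{Nie} in the remaining range. Their proofs lower the dimension until the planar theorem applies, so the planar gain of $s/2$ over the elementary bound is collected once. For lines the elementary bound is $\frac{n-1}{2}+s$, see~\cite{Hera}, and \eqref{eq:main} requires that gain $n-1$ times.

Two recent preprints of OpenAI prove the Kakeya maximal conjecture in $\R^3$~\cite{OA3} and the Kakeya set conjecture in $\R^4$~\cite{OA4}. The first gives $\dimH E\ge3s$ in $\R^3$, which is below \eqref{eq:main} whenever $s<1$. Orponen and Shmerkin~\cite{OS2}, and Cohen, Shmerkin, Wang and Zakharov~\cite{CSWZ}, obtained optimal estimates for spread-out families of planes. The projections $(x,v)\mapsto x+tv$ that govern lines are not spread out when $n\ge3$.

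\subsection{Proof outline}
Put $d=n-1$, and identify the line $\{(t,x+tv):t\in\R\}$ with $\ell=(x,v)\in\R^{2d}$. Write $\pi_t\ell=x+tv$ and $K_t=\ker\pi_t$.

\begin{enumerate}[label=\textbf{\arabic*.}]
\item \textbf{Local structure: Lemma~\ref{lem:product}.}
After magnification, a sticky family has the same statistics at all scales. Let $A$ describe a slice at height $t$, and $B$ the directions through one point of it. Then $\dim A+\dim B=d$. Comparing nearby heights shows that $A+uB$ is no larger than $A$, for an $s$-dimensional set of numbers $u$. Product structures of this kind go back to~\cite{KLT}, and are used in this way in~\cite{OS,OS2}.

\item \textbf{A sum-product theorem: Theorem~\ref{thm:ABC}.}
This forces $\dim A-\dim B\ge sd$, which is the desired bound, unless $B$ is too dense in a subspace or $A$ is too sparse in a quotient. As in Hochman's inverse theorem~\cite{Hochman}, subspaces along which $A$ is full organize the proof.

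\item \textbf{The obstructions: Propositions~\ref{prop:line} and~\ref{prop:hyp}.}
An obstructing subspace may depend on $t$ with no smoothness at all. If it is a line or a hyperplane, we attach to it an extremal subspace of $\R^{2d}$. The planar theorem shows that this subspace moves more slowly than the obstruction. On the other hand, $t$ is an eigenvalue of a matrix determined by it, and the two facts turn out to be incompatible.

\item \textbf{Conclusion: Theorem~\ref{thm:model}.}
When $d\le3$, these two cases suffice to exclude every obstruction.
\end{enumerate}

We measure size by Kolmogorov complexity, as Lutz and Stull~\cite{LS} did for planar Furstenberg sets. This replaces pigeonholing by the chain rule.

\section{Definitions and notation}\label{sec:def}

\subsection{Variables and information}
Fix a nonprincipal ultrafilter on $\mathbb N$. Limits in $k$ and the notation $o(\cdot)$ refer to it. A \emph{setting} consists of integers $N=N_k\to\infty$ and oracles $\omega=\omega_k$. Put $\delta=2^{-N}$. A \emph{variable} is a sequence $X=X_k$ in a fixed $\R^m$ with $|X|\le\delta^{-o(1)}$. Matrices, and subspaces of a fixed dimension, may be variables. Let
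\[
\ord X=\lim\frac{\log|X|}{\log\delta}.
\]
We call $X$ a \emph{unit} if $\ord X=0$ and \emph{small} if $\ord X>0$. If $\ord X\ge1$ we regard $X$ as zero.

For $0\le r\le1$, let $X[r]$ be $X$ rounded to the grid $2^{-\lfloor rN\rfloor}\mathbb Z^m$. With $C^\omega$ denoting Kolmogorov complexity relative to $\omega$, define
\[
H(\,\cdot\mid\cdot\,)=\lim N^{-1}C^\omega(\,\cdot\mid\cdot\,).
\]
Inside $H$, a variable $X$ stands for $X[1]$. By symmetry of information, $H$ satisfies the chain rule, and conditioning does not increase it. Variables are \emph{independent} if their joint information is the sum of the individual ones. We have $H(X[b]\mid X[a])\le m(b-a)$ for $a\le b$. If $Y$ is a computable function of $X$ with Lipschitz constant $\delta^{-o(1)}$, then $H(Y[r]\mid X[r])=0$.

To \emph{fix} a rounded variable is to append it to the oracle, which conditions every quantity on it. To pass to the \emph{window} $[a,b]$ of $X$ is to fix $X[a]$, replace $X$ by $\delta^{-a}(X-X[a])$, and replace $N$ by $(b-a)N$. Variables that are not magnified are called \emph{parameters}.

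A variable $X$ is \emph{$s$-Frostman} if $H(X[r])\ge sr$ for all $r$. It is \emph{regular} if $H(X[r])=r\dim X$ for all $r$, where $\dim X:=H(X)$.

\subsection{Type sets and copies}
The following construction is standard; see~\cite{HRSV}. Let $X,Y$ be rounded variables, and let $\phi$ run through a finite list of computable functions. The \emph{type set} $S$ consists of the grid points $x$ for which $C^\omega(\phi(x,Y))$ and $C^\omega(x,Y\mid\phi(x,Y))$ are at most their values at $x=X$. We may impose further enumerable conditions that $X$ satisfies, provided that they are described by $o(N)$ bits.

Since $S$ contains $X$ and can be enumerated from $Y$ and $o(N)$ bits,
\[
|S|\ge\delta^{-H(X\mid Y)+o(1)} .
\]
So for any $Z$ some $X'\in S$ has $H(X'\mid X,Y,Z)\ge H(X\mid Y)$. For this $X'$ the chain rule forces equality, up to $o(N)$, in the defining inequalities. Letting the list grow slowly with $k$, we obtain a \emph{copy of $X$ over $Y$}. Given $Y$, it is independent of $X$ and of any other prescribed variables. Any countable list of informations and orders takes the same values for $(X',Y)$ as for $(X,Y)$. Rational precisions suffice, by continuity.

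\subsection{Subspaces and zooms}
For a subspace $U$, let $Q_U$ be the orthogonal projection onto $U^\perp$.

\begin{definition}
Let $X$ be regular. A subspace $U$ is \emph{regular for $X$} if it is independent of $X$ and there is a number $h_X(U)$ with
\[
H\bigl((Q_UX)[b]\mid X[a],U\bigr)=(b-a)h_X(U)\qquad(0\le a\le b\le1).
\]
We then put $f_X(U)=\dim X-h_X(U)$.
\end{definition}

Thus $h_X(U)$ is the dimension of the projection and $f_X(U)$ that of the fibre. Regular subspaces used together are always jointly independent of $X$. Let $U\subset U'$ be regular, and fix $U$, $U'$ and $Q_{U'}X$. By the chain rule, the component $X_{U'/U}$ of $X$ in $U'\cap U^\perp$ is regular of dimension $f_X(U')-f_X(U)$. This number therefore lies between $0$ and $\dim U'-\dim U$. We write $X_U$ for $X_{U/0}$ and $X/U$ for $X_{\R^m/U}$.

Given a sequence of settings, a \emph{diagonal limit} takes its $j$th term from the $j$th setting. The term is chosen so that the first $j$ of the countably many quantities under consideration are within $1/j$ of their limits. For the variables $Y$ in use, these quantities always include the maximum over all subspaces $V$ of a given dimension of
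\begin{equation}\label{eq:fibre}
H\bigl(Y[b]\mid Y[a],(Q_VY)[b],V\bigr).
\end{equation}
Note that a maximizing subspace, chosen for each $k$, is itself a variable. A \emph{zoom of $X$ at depth $y$} is a diagonal limit of the windows $[y,y+\eta]$ as $\eta\to0$. A \emph{refinement} of $X$ is the result of repeated zooms and diagonal limits, with new parameters allowed at each stage.

In a zoom, small parameters become zero and units remain units. So after a zoom, any finitely many singular values and angles are each zero or a unit, and ranks, sums and intersections have an unambiguous meaning. We make such zooms without comment. For regular subspaces the chain rule then gives
\begin{equation}\label{eq:super}
f_X(U+U')+f_X(U\cap U')\ge f_X(U)+f_X(U').
\end{equation}

The next lemma is a form of the local entropy averages of Hochman and Shmerkin~\cite{HS}.

\begin{lemma}\label{lem:zoom}
Let $X$ be regular and let $P$ be a tuple of parameters. For almost every $y$, the zoom at depth $y$ has the following properties: $X$ is regular of the same dimension, $P$ is independent of $X$, and every subspace $V$ in $P$ is regular, say with $f_X(V)=f^y(V)$. A subspace that was regular keeps its value. If $U\subset V$ belong to $P$ and $U$ was regular, then
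\begin{equation}\label{eq:zoom}
H\bigl((Q_UX)[b]\mid(Q_UX)[a],(Q_VX)[b],P\bigr)\le\int_a^b\bigl(f^y(V)-f_X(U)\bigr)\dd y .
\end{equation}
\end{lemma}

\begin{proof}
Let $P_\eps=(P[\eps],U)$, taking $U=0$ if none is given. The function
$\iota_\eps(y)=H(X[y])-H(X[y]\mid P_\eps)$
is nondecreasing, Lipschitz and $O(\eps)$. Hence $\iota_\eps'(y)\to0$ for almost every $y$ as $\eps=2^{-j}\to0$. This gives the independence.

Let $V_\eps$ be a subspace within $O(\delta^\eps)$ of $V$ and determined by $P[\eps]$. The interval function
\[
\phi_\eps[a,b]=H\bigl((Q_{V_\eps}X)[b]\mid X[a],P_\eps\bigr)
\]
is superadditive and $O(b-a)$. The infimum of its sums over partitions of $[a,b]$ is additive, so it equals $\int_a^bh_\eps$ for a bounded function $h_\eps$. The remainder is nonnegative and superadditive, and has arbitrarily small partition sums. By the Vitali covering theorem its derivative is zero almost everywhere. Thus for almost every $y$,
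\[
\eta^{-1}\phi_\eps[y+\eta a,y+\eta b]\to(b-a)h_\eps(y)\qquad(\eta\to0).
\]
In a window shorter than $\eps$, the subspaces $V$ and $V_\eps$ cannot be distinguished. Replacing $P_\eps$ by the digits of $V$ visible in the window changes $\phi_\eps$ by at most the increment of $\iota_\eps$. So $h_\eps(y)$ converges, and $V$ is regular in the zoom with $h_X(V)=\lim h_\eps(y)$. If $V$ was regular, the same comparison shows that this is its old value.

The left side of \eqref{eq:zoom} is subadditive in $[a,b]$. When $b-a\le\eps$ we may replace $(V,P)$ by $(V_\eps,P_\eps)$ without decreasing it, and the chain rule then bounds it by $(b-a)h_X(U)-\phi_\eps[a,b]$. Sum over a fine partition and let $\eps\to0$.
\end{proof}

Let $F_j(X)$ be the largest value of $f_X(U)$ over regular $j$-dimensional subspaces in all refinements of $X$. The maximum exists because we allow diagonal limits.

\begin{lemma}[Transfer]\label{lem:transfer}
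Let $U\subset U'$ be regular for $X$. Fix $U$, $U'$, $(Q_UX)[a]$, $(Q_{U'}X)[b]$, and possibly other variables. Let $Y$ be the window $[a,b]$ of the component of $X$ in $U'\cap U^\perp$, and suppose that $Y$ is regular. If $f_Y(V/U)\ge c$ in a refinement of $Y$, then $f_X(V)-f_X(U)\ge c$ in a refinement of $X$, for a subspace $V$ of the same dimension between $U$ and $U'$. If $V$ was a variable of the original setting, it is the same subspace.
\end{lemma}

\begin{proof}
By the definition of a diagonal limit, for every $\eps>0$ some quantity \eqref{eq:fibre} for $Y$ exceeds $c-\eps$ times the length of its interval. That quantity is at most the left side of \eqref{eq:zoom} on the corresponding interval. So $f^y(V)-f_X(U)>c-\eps$ on a set of depths of positive measure. Take a diagonal limit as $\eps\to0$.
\end{proof}

\subsection{Two known estimates}
A $(\delta,g,C)$-set is a set of $\delta$-cubes of which every ball of radius $r\ge\delta$ contains a fraction at most $Cr^g$. The planar theorem reads as follows.

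\begin{theorem}[Ren--Wang, {\cite[Theorem~4.1]{RW}}]
Let $0<s\le1$, $0<g\le2$ and $\eps>0$. There is $\eta>0$ such that the following holds for small $\delta$. If each square of a $(\delta,g,\delta^{-\eta})$-set in $[0,1)^2$ meets a $(\delta,s,\delta^{-\eta})$-set of about $M$ dyadic $\delta$-tubes, then the total number of tubes is $\gtrsim\delta^{-\min\{g,(g+s)/2,1\}+\eps}M$.
\end{theorem}

Suppose that $X\in\R^2$ is $g$-Frostman, $u\in\R$ is $s$-Frostman, and the two are independent. Then
\begin{equation}\label{eq:RW}
H(X_1+uX_2\mid u)\ge\min\{g,(g+s)/2,1\}.
\end{equation}
Indeed, the type set of $(X,u)$ has density $\delta^{o(1)}$ in the product of its two projections. After a rescaling by $\delta^{o(1)}$, these are a $(\delta,g,\delta^{-o(1)})$-set and a $(\delta,s,\delta^{-o(1)})$-set. Keep the points with $M=\delta^{-H(u)+o(1)}$ partners. The pairs give at most $\delta^{-H(X_1+uX_2\mid u)-o(1)}M$ tubes, and \eqref{eq:RW} follows.

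The second estimate is a classical Fourier argument.

\begin{lemma}\label{lem:fourier}
Let $A,B\in\R^m$ and $u\in\R$ be independent, with $u$ being $s$-Frostman and $B$ regular. If $\dim B-F_{m-1}(B)>1-s$ and $H(A+uB\mid u)=H(A)$, then $H(A)=m$.
\end{lemma}

\begin{proof}
Put $\beta=\dim B-F_{m-1}(B)$. By \eqref{eq:zoom}, the information in $B$, given any slab of width $\delta^r$ containing it, is at most $\dim B-\beta r$. Include these bounds among the conditions defining the type set $S$ of $(A,B,u)$. Let $\lambda,\mu,\nu$ be the uniform measures on its three projections. Up to factors $\delta^{-o(1)}$, the measure $\mu$ gives mass at most $\rho^\beta$ to slabs of width $\rho\ge\delta$, and $\nu$ gives mass at most $\rho^s$ to intervals of length $\rho$.

The set $S$ has product measure $\delta^{o(1)}$, and for each value of $u$ its sums lie in $\delta^{-H(A)-o(1)}$ cubes. By Cauchy--Schwarz and Plancherel,
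\[
\iint_{|\xi|\le1/\delta}|\widehat\lambda(\xi)|^2|\widehat\mu(u\xi)|^2\dd\xi\dd\nu(u)\ge\delta^{H(A)-m+o(1)},
\qquad
\int_{|\xi|\le1/\delta}|\widehat\lambda|^2\le\delta^{H(A)-m-o(1)} .
\]
Recall the bilinear bound $|\iint e^{iRxy}\dd\sigma(x)\dd\nu(y)|\lesssim(Rpp')^{1/2}$, valid for probability measures on $[-1,1]$ that give mass at most $p$ and $p'$ to intervals of length $1/R$. Apply it, after rescaling, to the projection of $\mu*\check\mu$ in the direction of $\xi$, where $\check\mu$ is the reflection of $\mu$. This gives
\[
\int|\widehat\mu(u\xi)|^2\dd\nu(u)\le\delta^{-o(1)}|\xi|^{-(\beta+s-1)/2}.
\]
So for every $\eta>0$ the frequencies $|\xi|\ge\delta^{-\eta}$ are negligible in the first integral. The others contribute $O(\delta^{-m\eta})$. Hence $m-H(A)\le m\eta$.
\end{proof}

\section{A sum-product theorem in $\R^m$}

\begin{definition}
A \emph{stable triple} $(A,B,M)$ consists of regular variables $A,B$ and a matrix $M$, all independent, with $H(A+MB\mid M)=\dim A$. It is an \emph{$s$-triple in $\R^m$} if $A,B\in\R^m$ and $M=u$ is an $s$-Frostman scalar.

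A regular variable $X$ is \emph{$s$-thick} if $h_X(U)\ge s\codim U$, and \emph{$s$-thin} if $f_X(U)\le(1-s)\dim U$, for every regular subspace $U$ in every refinement.
\end{definition}

\begin{theorem}\label{thm:ABC}
Let $0<s<1$ and let $(A,B,u)$ be an $s$-triple in $\R^m$. If $A$ is $s$-thick and $B$ is $s$-thin, then
\[
\dim A-\dim B\ge sm .
\]
\end{theorem}

For $m=1$ this is a version of the $ABC$ theorem of~\cite{OS}. We first record some properties of a stable triple. Given $M$ and $B$, the sum $A+MB$ is a translate of $A$. So whenever the chain rule splits $H(A+MB\mid M)$ into terms, each term is at least the corresponding term for $A$. Since the totals agree, equality holds term by term. This has three consequences.

\begin{enumerate}[label=(S\arabic*)]
\item Refinements of the pair $(A,B)$, with $M$ as a parameter, are stable.

\item Given $M$, the sum $A+MB$ is independent of $B$. If $U\subset U'$ are fixed and regular for $A$, then
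\[
H\bigl(Q_U(A+MB)\mid Q_{U'}(A+MB),M\bigr)=f_A(U')-f_A(U).
\]
In particular, an $s$-triple gives $s$-triples $(A_{U'/U},B_{U'/U},u)$ when $U,U'$ are regular for both $A$ and $B$. Before fixing new subspaces, we replace $u$ by a copy over $(A,B)$ that is independent of them.

\item After a zoom, $f_A(\im M)\ge h_B(\ker M)$. Indeed, with $M$ fixed,
$f_A(\im M)=H(A+MB\mid Q_{\im M}A)\ge H(MB)$.
\end{enumerate}

The next lemma is our only use of the planar theorem. It allows $z$ and $w$ to be correlated, which will matter in Section~\ref{sec:moving}.

\begin{lemma}\label{lem:scalar}
Let $z,w,u\in\R$. Suppose that $u$ is independent of $(z,w)$, that $H(u)>0$, and that $w$ is regular with $\dim w>0$. If
\[
H(z[b]\mid z[a],w)\ge\alpha(b-a)\quad(0\le a\le b\le1),\qquad H(z+uw\mid u)\le\alpha,
\]
then $\alpha\ge\min\{1,\dim w+H(u)\}$.
\end{lemma}

\begin{proof}
Put $c=z+uw$. The hypotheses give $H(c[r]\mid u)=H(c[r]\mid u,w)=\alpha r$ for every $r$. Let $0<\mu<H(u)$, and let $\tau$ minimize $H(u[\tau])-\mu\tau$. Then $\tau<1$, and the window $[\tau,1]$ of $u$ is a $\mu$-Frostman variable $u'$.

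Put $z'=z+u[\tau]w$, which agrees with $c$ to precision $\tau$. Fix $u[\tau]$ and $z'[\tau]$. These carry no information about $w$. So in the window of length $1-\tau$ the pair
\[
X=\bigl(\delta^{-\tau}(z'-z'[\tau]),\,w\bigr)
\]
is $(\alpha+\dim w)$-Frostman and independent of $u'$. Also $X_1+u'X_2$ is, up to a bounded known translation, the window $[\tau,1]$ of $c$. By \eqref{eq:RW},
\[
\alpha\ge\min\{\alpha+\dim w,\ (\alpha+\dim w+\mu)/2,\ 1\}.
\]
Let $\mu\to H(u)$.
\end{proof}

\begin{lemma}\label{lem:three}
Let $(A,B,u)$ be an $s$-triple in $\R^m$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\dim B>0$, then $F_1(A)\ge s$.
\item If $F_{m-1}(B)<\dim B$, then $A$ is $s$-thick.
\item If $B$ is not $s$-thin, then $F_j(A)=j$ for some $j\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $(A',B')$ be a copy of $(A,B)$ over $(A+uB,u)$. Then
\[
H(A,B,A',B',u)=\dim A+2\dim B+H(u),\qquad A=A'+u(B'-B).
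\]
It follows that $A',B,B',u$ are independent. In particular $B'-B$ is a unit. For the line $L$ that it spans,
$H(A\mid Q_LA,L)\ge H(A\mid A',B,B')=H(u)\ge s$.
Now use \eqref{eq:zoom}.

(ii) By Lemma~\ref{lem:transfer}, the hypothesis passes to every nonzero quotient. So (i) extends any proper regular subspace by one dimension, in a refinement, while increasing $f_A$ by at least $s$. Repeat until the subspace is $\R^m$.

(iii) Take the least $j$ with $F_j(B)>(1-s)j$, and a subspace $U$ attaining $F_j(B)$. By transfer, $F_{j-1}(B_U)\le(1-s)(j-1)$. Lemma~\ref{lem:fourier}, applied to $(A_U,B_U,u)$, gives $f_A(U)=j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ABC}]
Put $\gamma=1-s$. The claim is immediate if $\dim B=0$ or $\dim A=m$, so we exclude these cases. For $m=1$ it follows from Lemma~\ref{lem:scalar}.

Let $m\ge2$. For every regular $U$, transfer shows that $B_U$ is thin and $A/U$ is thick. By induction it is enough to find a proper nonzero $U$ for which $A_U$ is thick and $B/U$ is thin. Observe that $A_U$ is thick as soon as
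\begin{equation}\label{eq:nearfull}
f_A(U)\ge\dim U-\gamma,
\end{equation}
because each $c$-dimensional quotient, $c\ge1$, then has dimension at least $c-\gamma\ge sc$.

Choose $U$ of the largest dimension satisfying \eqref{eq:nearfull} in some refinement. It is nonzero by Lemma~\ref{lem:three}(i). If it is proper, then $B/U$ is thin, since otherwise Lemma~\ref{lem:three}(iii) and transfer would enlarge $U$.

Otherwise $\dim A\ge m-\gamma$, and every regular hyperplane satisfies \eqref{eq:nearfull}. Since $\dim A<m$, Lemma~\ref{lem:fourier} provides a hyperplane $U$ with $h_B(U)\le\gamma$. This says that $B/U$ is thin.
\end{proof}

\section{Subspaces that move with the height}\label{sec:moving}

From now on $0<s<1$ and $\gamma=1-s$. Recall that $\pi_t(x,v)=x+tv$, so that
\[
K_t=\{(-te,e):e\in\R^d\},\qquad K_t^\perp=\{(e,te):e\in\R^d\}.
\]

\begin{definition}
A \emph{model} consists of independent variables $\ell=(x,v)\in\R^{2d}$ and $t\in\R$ such that $t$ is $s$-Frostman, both $\ell$ and $v$ are regular of dimension $d$, and $K_t$ is regular for $\ell$.
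\end{definition}

We write $f=f_\ell$ and $h=h_\ell$. In a model, $v[r]$ determines $\ell[r]$ for every $r$. So $K_\infty=\{v=0\}$ is regular, with $f(K_\infty)=0$. Every refinement of $\ell$ is again a model.

\begin{proposition}[No dense line]\label{prop:line}
No model has a regular line $W\subset K_t$ with $f(W)>\gamma$ such that, in every refinement,
\begin{equation}\label{eq:linehyp}
f(U)-f(W)\le\gamma(\dim U-1)\qquad\text{for all regular }U\text{ with }W\subset U\subset K_t .
\end{equation}
\end{proposition}

\begin{proposition}[No sparse hyperplane]\label{prop:hyp}
No model has a regular hyperplane $W\supset K_t$ with $h(W)<s$ such that, in every refinement,
\begin{equation}\label{eq:hyphyp}
h(U)>h(W)\codim U\qquad\text{for all regular }U\text{ with }K_t\subset U\subsetneq W .
\end{equation}
\end{proposition}

The rest of this section proves these two statements.

\subsection{Comparing two heights}

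\begin{lemma}\label{lem:neighbor}
Let $P$ be a tuple of parameters, independent of $\ell$, that contains an $s$-Frostman variable $\xi$. Let $0<s'<s$. There are $0<\eta\le\rho<1/4$ and a copy $P'$ of $P$, with the same relations to $\ell$, such that $(P,P')$ is independent of $\ell$, the difference $P'-P$ is small, and $\ord(\xi'-\xi)\ge\rho$. Once $P$ is fixed, $\delta^{-\rho}(\xi'-\xi)$ is $s'$-Frostman in a window of length $\eta$.
\end{lemma}

\begin{proof}
The Lipschitz function $\psi(r)=H(\xi[r]\mid P[\eps])$ is at least $sr-O(\eps)$. For small $\eps>0$ there is therefore $\rho\in(0,1/4)$ with $\psi'(\rho)>s'$. Let $P'$ be a copy of $P$ over $(\ell,P[\eps],\xi[\rho])$. Then $H(\xi'[\rho+r]\mid P)=\psi(\rho+r)-\psi(\rho)\ge s'r$ for small $r$. The other assertions hold by construction.
\end{proof}

\begin{lemma}\label{lem:product}
Let $P,P'$ be as above. Let $K$ be a regular subspace in $P$, and $K'$ its copy. Suppose that $0<\eta\le\sigma\le1/2$ and $\ord(K'-K)\ge\sigma$, and write
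\[
K'=\{w-\delta^\sigma Mw:w\in K\},\qquad M\colon K\to K^\perp .
\]
Fix $P$. Let $A$ be the window $[\sigma,\sigma+\eta]$ of $Q_K\ell$, and let $B=\ell-Q_K\ell$. Then $(A,B,M)$ is stable, with $\dim A=h(K)$ and $\dim B=f(K)$.
\end{lemma}

\begin{proof}
Since $K$ is regular, $A$ is regular of dimension $h(K)$, and it remains so given $\ell[\sigma]$. As $\ell[\sigma]$ determines $B$ to precision $\eta$, the variables $A$ and $B$ are independent. Since $(Q_K\ell)[\sigma]$ is fixed, $B$ is regular of dimension $f(K)$. The matrix $M$ is independent of both, because $(P,P')$ is independent of $\ell$.

The linear map $\ell\mapsto Q_K\ell+\delta^\sigma MB$ has kernel $K'$, and it agrees with $Q_K$ to precision $\sigma$. Its digits between $\sigma$ and $\sigma+\eta$ are those of $A+MB$. Hence $H(A+MB\mid M)=h(K')=h(K)$.
\end{proof}

Lemma~\ref{lem:transfer} applies to these $A$ and $B$. A subspace for $B$ transfers to a subspace of $K$, and a subspace for $A$ transfers to a subspace containing $K$.

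\begin{lemma}\label{lem:eigen}
Let $J$ be a matrix with eigenvalue $t$ and characteristic polynomial $\chi$. Suppose that each $\chi^{(i)}(t)$ is zero or a unit. Let $(J',t')$ be a copy with $t'-t$ small. If $\rho<1$ and $\ord(J'-J)>\rho$, then $\ord(t'-t)>\rho$.
\end{lemma}

\begin{proof}
Take the least $i\ge1$ for which $\chi^{(i)}(t)$ is a unit. Then $\chi^{(i-1)}(t)$ is zero, and the same holds for the copy. Taylor's formula gives
$|t'-t|\le\delta^{-o(1)}(|t'-t|^2+|J'-J|+\delta)$.
\end{proof}

Both propositions use coordinates made from copies. Let $(A,B,M)$ be stable, where $M$ is an $s'$-Frostman row or column vector. In particular $M$ is a unit. Choose $M_1,M_2,\dots$ successively, with $M_j$ a copy of $M$ over $(A,B,M_1,\dots,M_{j-1})$. Stop at the first $r$ for which the distance from $M$ to the span of $M_1,\dots,M_r$ is small. Then $M_1\wedge\dots\wedge M_r$ is a unit, the variables $A,B,M,M_1,\dots,M_r$ are independent, and every $(A,B,M_j)$ is stable. Zoom $(A,B)$ so that the finitely many subspaces used below are regular, and fix the $M_j$. We obtain
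\begin{equation}\label{eq:frame}
M=\sum_{j=1}^rc_jM_j,\qquad
\mu_j:=H(c_j\mid c_{j+1},\dots,c_r),\qquad
\sum_{j=1}^r\mu_j=H(M)\ge s' .
\end{equation}

\subsection{Proof of Proposition~\ref{prop:line}}

Suppose that $W$ exists. Put $\beta=f(W)$, and let $w=(-te,e)$ be a vector of length one spanning $W$.

\paragraph{Step 1: An extremal subspace.}
Pass to a refinement with a regular $K\supset W$ of the largest possible dimension such that
\begin{equation}\label{eq:Kmax}
f(K)=\beta+\dim K-1 .
\end{equation}
We have $K\cap K_\infty=0$, since otherwise $f(K)\le\dim K-1$. So $K=\{(-Jv,v):v\in V\}$ for a subspace $V$ and a matrix $J$ vanishing on $V^\perp$. The matrix $J$ is a function of $K$ with Lipschitz constant $\delta^{-o(1)}$, and $Je=te$. After another zoom, Lemma~\ref{lem:eigen} applies to $J$.

Let $P$ list these parameters. The vector $w$ determines $t$, so it is $s$-Frostman. Apply Lemma~\ref{lem:neighbor} with $\xi=w$ and $1-\beta<s'<s$. Then apply Lemma~\ref{lem:product} to $W$ with $\sigma=\rho$. We get a stable triple in which $B$ is a scalar of dimension $\beta$ and $M=-\delta^{-\rho}(w'-w)$, up to an error of order at least $\rho$. Since $\pi_t(w'-w)=(t-t')e'$, the vector $M$ lies in $\pi_t^{-1}(\R e)$ up to a small error. So do its copies.

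\paragraph{Step 2: The motion of $W$.}
Take the coordinates \eqref{eq:frame}. Let $Y_j$ be the span of $M_1,\dots,M_j$, and put $\alpha_j=f_A(Y_j)-f_A(Y_{j-1})$. We claim that
\begin{equation}\label{eq:alphaj}
\alpha_j\ge\min\{1,\beta+\mu_j\}.
\end{equation}
Property (S2) for $(A,B,M_j)$ gives
$\alpha_j=H(Q_{Y_{j-1}}(A+BM_j)\mid Q_{Y_j}A)\ge H(B)=\beta$.
This settles the case $\mu_j=0$.

If $\mu_j>0$, fix $c_{j+1},\dots,c_r$ and $Q_{Y_j}(A+BM)$. The latter does not involve $c_1,\dots,c_j$. Extend the $M_i$ to a basis, and let $z$ be the $j$th coordinate of $A$. Then $c_j$ is independent of $(z,B)$ and has information $\mu_j$. By (S2), $B$ is still regular of dimension $\beta$, and $H(z+c_jB\mid c_j)=\alpha_j$. Given $B$, the fixed sum is equivalent to $Q_{Y_j}A$, so $H(z[b]\mid z[a],B)=\alpha_j(b-a)$. Lemma~\ref{lem:scalar} gives \eqref{eq:alphaj}.

Since $\sum\mu_j>1-\beta$, summing yields
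\[
f_A(Y_r)\ge1+(r-1)\beta .
\]
Now $K_t$ is a hyperplane in $\pi_t^{-1}(\R e)$. So $Y_r\cap K_t$ contains a subspace $Y$ of dimension $r-1$, and $f_A(Y)\ge(r-1)\beta$. By transfer and \eqref{eq:linehyp}, $f_A(Y)\le(r-1)\gamma$. Hence $r=1$ and $f_A(Y_1)=1$. By transfer, in a refinement of $\ell$ we have
\begin{equation}\label{eq:fullline}
f(W+\R M)=\beta+1 .
\end{equation}
If the distance from $M$ to $K$ were a unit, \eqref{eq:super} would show that $K+\R M$ satisfies \eqref{eq:Kmax}. This is impossible, so
\begin{equation}\label{eq:wnear}
\ord\dist(w',K)>\rho .
\end{equation}

\paragraph{Step 3: The motion of $K$.}
We claim that $\sigma=\ord(K'-K)$ exceeds $\rho$. It is positive. If $\sigma\le\rho$, Lemma~\ref{lem:product} for $K$ gives a stable triple $(A^*,B^*,M^*)$ in which $M^*$ is a unit. By \eqref{eq:wnear}, $M^*w$ is small. So $W\subset\ker M^*$ after a zoom. By transfer,
\[
f_{B^*}(\ker M^*)\le\beta+\dim\ker M^*-1,
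\]
that is, $h_{B^*}(\ker M^*)\ge\rank M^*$. Now (S3) gives $f_{A^*}(\im M^*)=\rank M^*$. By transfer, $K+\im M^*$ satisfies \eqref{eq:Kmax} in a refinement. This contradicts the choice of $K$ and proves the claim.

Lemma~\ref{lem:eigen} now gives $\ord(t'-t)>\rho$. Therefore $\pi_tM$ is small, and the plane in \eqref{eq:fullline} lies in $K_t$. This contradicts \eqref{eq:linehyp}. \qed

\subsection{Proof of Proposition~\ref{prop:hyp}}

Suppose that $W$ exists. Put $\zeta=h(W)$, and let $\xi=(e,te)$ be a normal to $W$ of length one.

\paragraph{Step 1: An extremal subspace.}
Pass to a refinement with a regular $K\subset W$ of the smallest possible dimension such that $h(K)=\zeta$. Every nonzero linear function of $v$ has information $1>\zeta$, so $K^\perp$ contains no nonzero vector $(0,p)$. Hence $K^\perp=\{(p,Jp):p\in V\}$, where $J$ vanishes on $V^\perp$ and $Je=te$. As before, we arrange that Lemma~\ref{lem:eigen} applies.

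Apply Lemma~\ref{lem:neighbor} to $\xi$ with $\zeta<s'<s$, and then Lemma~\ref{lem:product} to $W$ with $\sigma=\rho$. We get a stable triple in which $A$ is a scalar of dimension $\zeta$, and $M$ is the functional $\delta^{-\rho}(\xi'-\xi)$ on $W$, up to an error of order at least $\rho$. Since
\begin{equation}\label{eq:xi}
\xi'-\xi=(e'-e,\,t(e'-e))+(t'-t)(0,e'),
\end{equation}
the vector $M$ and its copies lie in $K_t^\perp+\R(0,e)$ up to small errors.

\paragraph{Step 2: The motion of $W$.}
Take the coordinates \eqref{eq:frame}. Put $w_j=M_jB$ and $\beta_j=H(w_j\mid w_1,\dots,w_{j-1})$. Stability of $(A,B,M_j)$ gives $\beta_j\le H(w_j)\le\zeta$. We claim that
\begin{equation}\label{eq:betaj}
\beta_j>0\quad\Longrightarrow\quad\beta_j+\mu_j\le\zeta .
\end{equation}
We may assume $\mu_j>0$. Fix $w_1,\dots,w_{j-1}$ and $c_{j+1},\dots,c_r$, and put $z=A+\sum_{i>j}c_iw_i$. Then $w_j$ is regular of dimension $\beta_j$, and $c_j$ is independent of $(z,w_j)$ with information $\mu_j$. Conditioning on all of $B$ gives $H(z[b]\mid z[a],w_j)\ge\zeta(b-a)$. Given $M$, the number $z+c_jw_j$ is a translate of $A+MB$, so $H(z+c_jw_j\mid c_j)\le\zeta$. As $\zeta<1$, Lemma~\ref{lem:scalar} proves \eqref{eq:betaj}.

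Suppose that $r\ge2$. The span of $\xi,M_1,\dots,M_r$ contains an $r$-dimensional subspace of $K_t^\perp$ through $\xi$. Its orthogonal complement $U$ satisfies $K_t\subset U\subsetneq W$. By transfer and \eqref{eq:hyphyp},
\[
\sum_{j=1}^r\beta_j\ge h_B(U)>(r-1)\zeta .
\]
Since each $\beta_j\le\zeta$, all of them are positive. Summing \eqref{eq:betaj} gives $r\zeta>(r-1)\zeta+s'$, which is false.

So $r=1$. Then $\mu_1>\zeta$, and \eqref{eq:betaj} forces $\beta_1=0$. By transfer, in a refinement of $\ell$ we have
\begin{equation}\label{eq:empty}
h(W\cap\ker M)=\zeta .
\end{equation}
By \eqref{eq:super} and the minimality of $K$, the restriction of $M$ to $K$ is small. In other words, the restriction of $\xi'$ to $K$ has order greater than $\rho$.

\paragraph{Step 3: The motion of $K$.}
Suppose that $\sigma=\ord(K'-K)\le\rho$, and let $(A^*,B^*,M^*)$ be the triple of Lemma~\ref{lem:product} for $K$. Again $M^*$ is a unit. As $\xi'$ vanishes on $K'$, Step~2 shows that $\xi\circ M^*$ is small. So $\im M^*\subset W$ after a zoom. By transfer,
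\[
f_{A^*}(\im M^*)\le f(W)-f(K)=0 .
\]
Now (S3) gives $h_{B^*}(\ker M^*)=0$. By transfer, $h(\ker M^*)=\zeta$ in a refinement, which contradicts the minimality of $K$.

Thus $\ord(K'-K)>\rho$, and Lemma~\ref{lem:eigen} gives $\ord(t'-t)>\rho$. By \eqref{eq:xi}, $M$ lies in $K_t^\perp$ up to a small error. The subspace in \eqref{eq:empty} therefore contains $K_t$. It has codimension two, and this contradicts \eqref{eq:hyphyp}. \qed

\section{The Furstenberg bound for models}\label{sec:bound}

\begin{theorem}\label{thm:model}
If $d\le3$, every model satisfies $f(K_t)\le(1-s)d/2$.
\end{theorem}

\begin{proof}
Put $q=f(K_t)$. For a subspace $U\subset\R^d$, let
\[
U^-=\{(-te,e):e\in U\},\qquad U^+=\pi_t^{-1}U .
\]
Let $s'<s$. Apply Lemma~\ref{lem:neighbor} with $\xi=t$, and Lemma~\ref{lem:product} to $K_t$, using the coordinates $(\pi_t\ell,v)$. Since $\pi_{t'}\ell=\pi_t\ell+(t'-t)v$, we get an $s'$-triple $(A,B,u)$ in $\R^d$ with
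\[
\dim A=d-q,\qquad\dim B=q .
\]
If $U^\pm$ are regular and included among the parameters, then $f_A(U)=f(U^+)-q$ and $f_B(U)=f(U^-)$. We can form this triple in any refinement.

\paragraph{Step 1: $f(U^-)\le\gamma\dim U$ in every refinement.}
Choose $V\subset\R^d$ of the largest possible dimension, in some refinement, such that $f(V^+)-q=\dim V$ and either $V=0$ or $f(V^-)>\gamma\dim V$. In every further refinement,
\begin{equation}\label{eq:aboveV}
f(U^-)-f(V^-)\le\gamma(\dim U-\dim V)\qquad(U\supset V).
\end{equation}
Otherwise take a counterexample $U$ of least dimension. By transfer, Lemma~\ref{lem:fourier} applies to $(A_{U/V},B_{U/V},u)$ when $s'$ is close to $s$. It gives $f(U^+)-q=\dim U$, so $U$ could replace $V$.

We show that $V=0$. If $\dim V=1$, then \eqref{eq:aboveV} contradicts Proposition~\ref{prop:line}. If $\dim V=d$, then $q=0$, although $q>\gamma d$. The remaining case is $d=3$ and $\dim V=2$. Then $q>2\gamma$, and $W=V^+$ is a hyperplane with $h(W)=1-q<s$. For $K_t\subset U\subsetneq W$ we have $f(U)\le q+\dim U-3$, so
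\[
h(U)\ge h(W)+\codim U-1>h(W)\codim U .
\]
This contradicts Proposition~\ref{prop:hyp}. So $V=0$, and \eqref{eq:aboveV} is the assertion of this step.

\paragraph{Step 2: $h(U^+)\ge s\codim U$ in every refinement.}
Otherwise take a counterexample of the largest codimension $c$. If $c=1$, it contradicts Proposition~\ref{prop:hyp}. If $c\ge2$, then $d-q<sc+(d-c)$. By Step~1 and transfer,
\[
\dim B=q>2\gamma\ge(d-1)\gamma\ge F_{d-1}(B).
\]
Lemma~\ref{lem:three}(ii) now gives $h(U^+)\ge s'c$ for every $s'<s$, a contradiction.

\paragraph{Step 3: Conclusion.}
By the first two steps and transfer, $B$ is $s'$-thin and $A$ is $s'$-thick. Theorem~\ref{thm:ABC} gives $d-2q\ge s'd$. Let $s'\to s$.
\end{proof}

To treat $d\ge4$ in the same way, one would need versions of Propositions~\ref{prop:line} and~\ref{prop:hyp} for subspaces of higher dimension and codimension. We have not proved these.

\section{The passage to Hausdorff dimension}

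Let $C^\omega_N(p)$ be the complexity of a point $p$ rounded to precision $2^{-N}$. The point-to-set principle of J.~Lutz and N.~Lutz~\cite{LL} states that every set $Z\subset\R^m$ satisfies
\[
\dimH Z=\min_\omega\sup_{p\in Z}\liminf_{N\to\infty}\frac{C^\omega_N(p)}{N},
\qquad
\dimP Z=\min_\omega\sup_{p\in Z}\limsup_{N\to\infty}\frac{C^\omega_N(p)}{N}.
\]

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to treat $s<1$. After permuting coordinates and passing to a subfamily, we may assume that $\LL\subset\R^{2d}$ and that its slopes $v$ form a set of Hausdorff dimension $d$. Choose one oracle $\omega$ that attains the first minimum for $E$ and the second for $\LL$.

For each $k$, choose $\ell_k\in\LL$ whose slope has lower complexity rate greater than $d-1/k$ relative to $\omega$. The upper rate of $\ell_k$ is at most $d$. Next choose $p_k=(t_k,\pi_{t_k}\ell_k)\in E$ such that $t_k$ has lower rate greater than $s-1/k$ relative to $(\omega,\ell_k)$. Finally choose $N_k$ with $C^\omega_{N_k}(p_k)\le(\dimH E+1/k)N_k$. We take $N_k$ so large that the preceding estimates hold, within $1/k$, at all precisions beyond $N_k/k$, and that $|\ell_k|,|t_k|\le2^{N_k/k}$. In the resulting setting,
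\[
H(\ell[r])=H(v[r])=dr,\qquad H(t[r]\mid\ell)\ge sr,\qquad H(p)\le\dimH E .
\]
By Lemma~\ref{lem:zoom} with parameters $t$ and $K_t$, the zoom of $\ell$ at almost every depth is a model. So \eqref{eq:zoom} and Theorem~\ref{thm:model} give
\[
H(\ell\mid p)=H(\ell\mid\pi_t\ell,t)\le\int_0^1f^y(K_t)\dd y\le\frac{(1-s)d}{2}.
\]
Consequently
\[
\dimH E\ge H(p)=H(p\mid\ell)+H(\ell)-H(\ell\mid p)\ge s+\frac{(1+s)d}{2}.
\]
With $d=n-1$, this is \eqref{eq:main}.
\end{proof}

\section{Sharpness}

We repeat the lattice example periodically in the binary digits. Orponen and Ren~\cite{OR} gave related discretized examples in the plane.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
For $s=1$, take the closed unit ball and the lines through the origin. Let $s<1$. Choose a large integer $P_1$, and put
\[
P_{k+1}=P_k^4,\qquad S_k=\lceil sP_k\rceil,\qquad A_k=\lceil(P_k+S_k)/2\rceil,\qquad P_0=0 .
\]
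Let $\langle j\rangle_k\in\{1,\dots,P_k\}$ be the residue of $j$ modulo $P_k$.

\paragraph{The heights.}
Let $D$ be the set of $j$ such that $P_{k-1}^3<j\le P_k^3$ and $\langle j\rangle_k\le S_k$ for some $k$. Let $T\subset[0,1]$ consist of the numbers whose binary digits vanish outside $D$. The set $D$ has lower density $s$, so $\dimH T=s$. The density of $D$ in $[1,P_k^3]$ also tends to $s$.

\paragraph{The lines.}
Put $\theta_k=-1-\sum_{i\le k}2^{-A_i}$ and $\theta=\lim\theta_k$. Define affine functions
\[
g_j(t)=
\begin{cases}
2^{-j}\dfrac{t-\theta_{k-1}}{\theta-\theta_{k-1}},&\text{if }P_k^2<j\le P_k^3\text{ and }\langle j\rangle_k>A_k\text{ for some }k,\\[8pt]
2^{-j},&\text{otherwise.}
\end{cases}
\]
Let $\mathcal G$ be the set of sums $\sum_{j\ge1}\epsilon_jg_j$ with $\epsilon_j\in\{0,1\}$. The coefficients of $g_j$ are $O(2^{-j+\sqrt j})$, so $\mathcal G$ is compact with upper box dimension at most $1$. Since $g_j(\theta)=2^{-j}$, the values $g(\theta)$, for $g\in\mathcal G$, fill $[0,1]$.

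\paragraph{The covering.}
Put $N=P_k^3$, and let $t$ be an element of $T$ truncated after $N$ digits. Every nonzero digit of $t$ and of $-\theta_{k-1}$ is at a position $i$ with $i=0$ or $\langle i\rangle_k\le S_k$. For $j$ in the first case of the definition at level $k$,
\[
g_j(t)=-2^{-(j-A_k)}(t-\theta_{k-1})+O(2^{-2N}).
\]
Since $P_k-A_k+S_k\le A_k$, the main term is a sum of numbers $\pm2^{-i}$ with $\langle i\rangle_k\le A_k$.

So the indices $P_k^2<j\le N$ contribute to $g(t)$ a sum of $O(N^2)$ such numbers with $i\le N$, up to an error $O(N^22^{-N})$. Grouping them by periods shows that this sum takes at most $(CN^22^{A_k})^{P_k^2}$ values. The indices $j\le P_k^2$ allow $2^{o(N)}$ choices, and the indices $j>N$ contribute $O(2^{-N})$. Thus $\{g(t):g\in\mathcal G\}$ is covered by $2^{((1+s)/2+o(1))N}$ intervals of length $2^{-N}$. It follows that the compact set
\[
E_0=\{(t,g^1(t),\dots,g^d(t)):t\in T,\ g^1,\dots,g^d\in\mathcal G\}
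\]
has Hausdorff dimension at most $s+(1+s)d/2$.

\paragraph{The directions.}
The projective map $(t,x)\mapsto(1,x)/(t-\theta)$ is bi-Lipschitz near $E_0$, and it acts linearly on the parameters of lines. It sends the graph of $g\in\mathcal G^d$ to a line of slope $g(\theta)$. The image family therefore has packing dimension $d$ and contains every slope in $[0,1]^d$. Each of its lines meets the image of $E_0$ in dimension at least $s$. Finitely many rotated copies supply all directions.
\end{proof}

\end{document}
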